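\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem*{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{question}{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\pr}{pr}

\title[Real-analytic foliations]{Real-analytic foliations: the $h$-principle in codimension greater than one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
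Thurston proved that the existence of a smooth foliation of codimension $q\ge2$ on a closed manifold is a problem of homotopy theory. His construction uses holonomy maps with compact support, so it does not produce analytic foliations.

We prove that the theorem holds in the real-analytic category. In particular, a closed manifold with $q\ge 2$ independent vector fields carries an analytic foliation of codimension $q$. When the leaves have dimension at least two, we can also prescribe finitely many holonomy maps of a transverse torus.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Analytic foliations. Haefliger's construction}
Throughout the paper, ``analytic'' means real-analytic and ``smooth'' means $C^\infty$. The manifold $M$ has dimension $n=p+q$, where $p\ge1$, and all foliations have codimension $q$.

An \emph{analytic Haefliger structure} $\cH$ on $M$ is given by an open cover $\{U_i\}$, smooth maps $f_i\colon U_i\to\R^q$, and germs $\gamma_{ji}^x$ of analytic diffeomorphisms of $\R^q$ at $f_i(x)$, for $x\in U_i\cap U_j$. Locally in $x$, these germs must come from one diffeomorphism, and
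$$
f_j=\gamma_{ji}^x\circ f_i \ \text{ near } x,\qquad \gamma^x_{kj}\circ\gamma^x_{ji}=\gamma^x_{ki}.
$$
Such structures pull back under arbitrary smooth maps. For example, any smooth map to an analytic $q$-manifold defines one. The derivatives of $\gamma_{ji}^x$ define the \emph{normal bundle} $\nu\cH$, and the maps $df_i$ define the \emph{differential} $d\cH\colon TM\to\nu\cH$.

If $d\cH$ is onto, then $\cH$ is called a \emph{transversely analytic foliation}. If $M$ and the submersions $f_i$ are analytic as well, it is an \emph{analytic foliation}. The following standard fact is proved in Appendix~\ref{app}.

\begin{proposition}\label{prop-model}
On a closed analytic manifold, every transversely analytic foliation is isotopic, together with its transverse structure, to an analytic foliation.
\end{proposition}

\subsection{Formal foliations and Thurston's theorem}

\begin{definition}
A \emph{formal analytic foliation} is a pair $(\cH,A)$, where $\cH$ is an analytic Haefliger structure and $A\colon TM\to\nu\cH$ is a bundle epimorphism. It is \emph{genuine} on an open set if $A=d\cH$ there.
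\end{definition}

A \emph{homotopy} of such pairs is an analytic Haefliger structure on $M\times[0,1]$ with an epimorphism from the pullback of $TM$ onto its normal bundle. In particular, it yields a homotopy of the plane fields $\ker A$. Allowing smooth germs $\gamma^x_{ji}$, we get formal smooth foliations.

\begin{theorem}[W. Thurston \cite{Th}]\label{th-Th}
For $q\ge2$, every formal smooth foliation is homotopic to a smooth foliation.
\end{theorem}

Other proofs were found by Y.~Eliashberg and N.~Mishachev \cite{EM3} and by G.~Meigniez \cite{Me}. All three proofs introduce non-trivial holonomy maps that are the identity on an open set. Hence they leave the analytic category, even if the initial Haefliger structure is trivial.

\subsection{Existence of analytic foliations and Main Theorem}

\begin{question}\label{q-main}
Is every formal analytic foliation homotopic to an analytic foliation?
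\end{question}

On open manifolds this is true, by the theory of A.~Haefliger \cite{H70,H71}. On closed manifolds it is false for $q=1$: a closed manifold with finite fundamental group has no analytic foliation of codimension one \cite{H58}. For recent analytic constructions in codimension one, on the level of homology classes, see \cite{KMM}.

As far as we know, the remaining case of closed manifolds and $q\ge2$ was open. It is settled by the first part of our result.

\begin{maintheorem}
Let $(\cH,A)$ be a formal analytic foliation of codimension $q\ge2$ on a compact analytic manifold $M$.
\begin{enumerate}
\item If $M$ is closed, then $(\cH,A)$ is homotopic to an analytic foliation. More generally, if $(\cH,A)$ is genuine near a closed set $K\supset\partial M$, then it is homotopic to a transversely analytic foliation relative to a neighborhood of $K$.
\item Suppose that $M$ is closed and $p\ge2$. Let $g_1,\dots,g_m$ be analytic diffeomorphisms of $\T^q=\R^q/\mathbb Z^q$ isotopic to the identity. Then the analytic foliation can be chosen to have a transversal, analytically identified with $\T^q$, on which each $g_i$ is a globally defined holonomy map.
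\end{enumerate}
\end{maintheorem}

\begin{corollary}
A plane field of codimension $q\ge2$ on a closed analytic manifold is homotopic to the tangent field of an analytic foliation if and only if its normal bundle is the normal bundle of an analytic Haefliger structure. This holds whenever the normal bundle is flat, for instance trivial.
\end{corollary}

\begin{proof}
Necessity is clear, and sufficiency follows from Part 1. For a flat bundle, take $f_i=0$ and let $\gamma_{ji}$ be its locally constant transition matrices.
\end{proof}

Thus every sphere $S^{4k+3}$ has an analytic foliation of codimension two. A closed parallelizable $n$-manifold has analytic foliations of all codimensions $2,\dots,n-1$. For $S^7$, the only missing codimension is the one excluded by Haefliger.

\begin{question}
For $q\ge 2$, is every smooth Haefliger structure homotopic to an analytic one?
\end{question}

We do not know. In particular, we do not claim the analytic version of Thurston's corollary that every $2$-plane field is homotopic to a foliation. In dimensions $n\ge4$, Main Theorem reduces it to a lifting problem for the classifying space of analytic Haefliger structures.

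\subsection{The method}
Our proof has parallels with two ideas that N.~Goncharuk \cite{Go} used to construct analytic circle diffeomorphisms with intersecting bubbles.

The first is realization by gluing \cite[Sec. 6]{Go}. An analytic system is assembled from analytic models and analytic transition maps, and the underlying manifold is identified with the standard one only at the end. Our models are flows in dimension $q+1$, glued along transversals. A flow satisfies no integrability condition, so we may design it smoothly and then approximate it. This gives Part 1.

The second is the Diophantine quotient \cite[Sec. 4]{Go}: one arranges that the quotient of two maps is analytically conjugate to a rotation, and then works in the linearizing chart. We use this in Part 2 only, in the form due to V.~Arnold and M.~Herman \cite{Ar,He}.

The plan of first simplifying the singularities of a Haefliger structure and then removing them one at a time comes from \cite{EM3}. Our insertions are related to the plugs of F.~W.~Wilson \cite{Wi}. Analytic plugs were used by G.~and K.~Kuperberg \cite{KK} to modify flows that are already non-singular. The new step is Lemma~\ref{lem-fold}, which removes a singularity by means of a single flow.

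\section{Main Lemmas}

Let $V$ be an analytic $q$-manifold, let $t$ be the second coordinate on $V\times\R$, and let $\pr\colon V\times\R\to V$ be the projection. Suppose that on an open set $U\subset M\setminus\partial M$, the structure $\cH$ is given by a smooth map $f\colon U\to V$. Then $\nu\cH=f^*TV$ on $U$.

\begin{definition}
The pair $(\cH,A)$ \emph{comes from a flow} on $U$ if $A=(f,s)^*\Theta$ on $U$, where for some $a<a'$,
\begin{itemize}
\item $s\colon U\to\R$ is smooth and $L=\{s\le a'\}$ is compact;
\item $\Theta\colon T(V\times\R)\to\pr^*TV$ is a smooth epimorphism equal to $d\pr$ for $t\ge a$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem-glue}
If $(\cH,A)$ comes from a flow on $U$, then it is homotopic, relative to $M\setminus L$, to a formal analytic foliation that is genuine on $U$. On $L$, the new foliation is $(f,s)^*\cL$, where $\cL$ is a transversely analytic one-dimensional foliation with tangent field arbitrarily close to $\ker\Theta$.
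\end{lemma}

Put $\Sigma=S^{q-1}$. Let $\cO$ be a neighborhood of $[-1,1]\times\{0\}$ in $\R\times\R^p$, let $Q$ be a non-degenerate quadratic form on $\R^p$, and put
$$
h(z,x)=z^3-3z+Q(x).
$$
Let $J$ be an open interval containing $h(\cO)$. Give $V=\Sigma\times J$ any analytic structure compatible with its smooth structure.

\begin{definition}
A \emph{double fold} is the formal analytic foliation on $\Sigma\times\cO$ given by
\begin{equation}\label{eq-fold}
f(y,z,x)=(y,h(z,x))\in V,\qquad A=(dy,\ dh-b_0\,dz).
\end{equation}
Here $b_0(z,x)$ is supported in a small neighborhood of $[-1,1]\times\{0\}$, and $3z^2-3-b_0(z,0)>0$. The epimorphism $A$ is called the \emph{regularized differential} of $f$.
\end{definition}

The condition on $b_0$ is convex, so its choice does not matter up to homotopy.

\begin{lemma}\label{lem-fold}
For $q\ge2$, a double fold is homotopic, with compact support in $\Sigma\times\cO$, to a formal analytic foliation that comes from a flow on $\Sigma\times\cO$.
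\end{lemma}

These two lemmas give Part 1. For Part 2 we need one more.

\begin{lemma}\label{lem-hol}
Let $q\ge2$, and let $g_1,\dots,g_m$ be as in Main Theorem. There exist a transversely analytic foliation $\cG$ of $\R^2\times\T^q$, a compact surface $\Delta\subset\R^2$ and a point $o\in\Delta$ with the following properties.
\begin{enumerate}
\item[(a)] Over $\Delta$, the foliation is transverse to the tori $\{\zeta\}\times\T^q$. It induces the standard analytic structure on $\{o\}\times\T^q$, and each $g_i$ is the holonomy along a loop in $\Delta$.
\item[(b)] The isomorphism $d\cG\colon T\T^q\to\nu\cG$ over $\Delta\times\T^q$ extends to an isomorphism of these bundles over $\R^2\times\T^q$.
\end{enumerate}
\end{lemma}

\section{Proof of the Main Theorem modulo Lemmas \ref{lem-glue}, \ref{lem-fold} and \ref{lem-hol}}

\subsection{Part 1: Existence of a foliation}\label{sec-part1}
We use the theorem on special folded mappings.

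\begin{theorem}[Y. Eliashberg \cite{El}; see {\cite[Sec. 2]{EGM}} for this form]\label{th-El}
Let $D$ be a closed $n$-ball, $n>q$. Let $f\colon D\to\R^q$ be smooth, and let $A\colon TD\to\R^q$ be an epimorphism equal to $df$ near $\partial D$. Then $(f,A)$ is homotopic, relative to a neighborhood of $\partial D$, to a pair $(f',A')$ such that $A'=df'$ outside finitely many disjoint open sets $\Sigma\times\cO_j$. On each of these sets, $(f',A')$ is a pair of the form \eqref{eq-fold} composed with a local diffeomorphism $\Sigma\times J_j\to\R^q$.
\end{theorem}

Recall the graph of a Haefliger structure \cite{H70,H71}. Gluing small neighborhoods of the graphs of $f_i$ in $U_i\times\R^q$ by the maps $\id\times\gamma_{ji}$, one obtains an analytic manifold $E$, an analytic foliation $\cE$ on it, and a smooth map $\sigma\colon M\to E$ with $\cH=\sigma^*\cE$. Any homotopy of $\sigma$, covered by a homotopy of epimorphisms $TM\to\nu\cE$, is a homotopy of formal analytic foliations.

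Take a triangulation of $M$ so fine that $\sigma$ maps each simplex into a foliation chart $\R^n\times\R^q$, and $(\cH,A)$ is genuine near all simplices that meet $K$. Transversality to $\cE$ is an open condition invariant under diffeomorphisms of $M$. So Gromov's local $h$-principle \cite[Sec. 7.2]{EM} applies. After a homotopy that is fixed near these simplices and $C^0$-small on $\sigma$, the pair becomes genuine near the $(n-1)$-skeleton.

In each remaining $n$-simplex, take a ball $D$ whose interior contains the closure of the set where $A\ne d\cH$. Apply Theorem~\ref{th-El} to the $\R^q$-component of $\sigma|_D$. Now the formal foliation is genuine except for finitely many disjoint double folds. Their targets $\Sigma\times J_j$ carry the analytic structures pulled back from $\R^q$.

Apply Lemma~\ref{lem-fold} and then Lemma~\ref{lem-glue} to each double fold. The result is a transversely analytic foliation, and nothing has changed near $K$. For closed $M$, Proposition~\ref{prop-model} makes it analytic. Part 1 is proved.

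\subsection{Part 2: Prescribed holonomy}
By Part 1, we may start with a foliation.

\medskip\noindent\textbf{Create a transverse torus.}
Take a foliation chart $U=\R^q\times\R^p$ with $f(y,x)=y$, and let $B^q\subset\R^q$ be the open unit ball. Embed $\T^{q-1}\times D^2$ in $B^q\times(0,1)$, and let $Z$ be its boundary. The Gauss map $Z\to S^q$ has degree $\chi(\T^{q-1}\times D^2)=0$, so it is null-homotopic. Hence there is a homotopy of non-vanishing vector fields $v_\lambda$, compactly supported in $B^q\times(0,1)$, from $v_0=\partial_t$ to a field transverse to $Z$. Cover it by epimorphisms $\Theta_\lambda$ with kernels $\R v_\lambda$, equal to $d\pr$ for $\lambda=0$ and outside the support.

Put $s(y,x)=|x|^2-1+\rho(y)$, where $\rho\ge0$ is proper and vanishes on $B^q$. The map $(f,s)$ is a submersion over $B^q\times(0,1)$, so all $(f,s)^*\Theta_\lambda$ are onto. Apply Lemma~\ref{lem-glue} to $(f,s)^*\Theta_1$, with $\cL$ transverse to $Z$.

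The preimage of a thin collar of $Z$ along $\cL$ is $S^{p-1}\times(-\eps,\eps)\times Z$, foliated by the fibers of the projection to $Z$. With its transverse analytic structure, $Z$ is analytically diffeomorphic to $\T^q$, because a closed manifold has a unique analytic structure up to diffeomorphism \cite{Gr}. So the new foliation contains a product $D^p\times\T^q$, on which it is given by the projection to $\T^q$.

\medskip\noindent\textbf{Insert $\cG$.}
Let $A$ be the differential of the new foliation. Since $p\ge2$, we may embed $\Delta$ in the interior of $D^p$. Choose a smooth map $F\colon D^p\to\R^2$ that is the identity on $\Delta$ and equals $o$ near $\partial D^p$. Put $F_\lambda=(1-\lambda)o+\lambda F$, and replace the foliation on $D^p\times\T^q$ by
$$
\cH_\lambda=(F_\lambda\times\id)^*\cG .
$$
Lemma~\ref{lem-hol}(b) identifies all the normal bundles with $T\T^q$. So $(\cH_\lambda,A)$ is a homotopy of formal analytic foliations.

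On $K=\Delta\times\T^q$, both $A$ and $d\cH_1$ are the identity on $T\T^q$. Thus their convex combinations are onto near $K$, and we can deform $A$ to equal $d\cH_1$ near $K$. Apply Part 1 relative to $K$, and then Proposition~\ref{prop-model}. By Lemma~\ref{lem-hol}(a), the resulting foliation has the required holonomy. Part 2 is proved.

\section{Proof of Lemma \ref{lem-glue}}

The line bundle $\ker\Theta$ is orientable, since $\ker\Theta\oplus\pr^*TV\cong\R\oplus\pr^*TV$. So it is spanned by a smooth vector field $v$ that equals $\partial_t$ for $t\ge a$. Take a relatively compact open set $V_0\subset V$ containing $f(L)$, and a bounded open interval $I$ containing $s(L)$ and $[a,a']$.

\medskip\noindent\textbf{Choose an analytic model.}
By Grauert's embedding theorem \cite{Gr} and polynomial approximation, there is an analytic vector field $\tilde v$ on $V\times\R$ that is arbitrarily $C^2$-close to $v$ on a compact neighborhood of $\overline{V_0\times I}$. Its orbits form an analytic foliation there. Let $\phi^t$ be its flow. The map
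$$
(u,t)\mapsto\phi^{\,t-a'}(u,a'),\qquad u\in V_0,\quad t\in I,\quad t\ge a,
$$
is $C^1$-close to the inclusion. Interpolating between the two, we get a smooth map $\Psi\colon V_0\times I\to V\times\R$ that is $C^1$-close to the inclusion and is given by this formula for $t$ near $a'$.

Let $\cL$ be the pullback of the orbit foliation under $\Psi$. It is transversely analytic, and $T\cL$ is close to $\ker\Theta$. For $t$ near $a'$, it is given by $\pr$. This is an equality of \emph{analytic} Haefliger structures, because $V_0\times\{a'\}$ is an analytic transversal to $\tilde v$.

Choose an epimorphism $\tilde\Theta$ close to $\Theta$, with kernel $T\cL$, equal to $d\pr$ for $t$ near $a'$. It identifies $\nu\cL$ with $\pr^*TV$.

\medskip\noindent\textbf{Glue the model to $\cH$.}
Consider the maps
$$
\Phi_\lambda=\bigl(f,\ (1-\lambda)a'+\lambda s\bigr)\colon L\to V_0\times I,\qquad \lambda\in[0,1].
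$$
The structure $\Phi_\lambda^*\cL$ is given by $f$ wherever $s$ is close to $a'$, uniformly in $\lambda$. So it glues with $\cH|_{M\setminus L}$, and we get a homotopy $\cH_\lambda$ of analytic Haefliger structures on $M$. Since $\Phi_0=(f,a')$, we have $\cH_0=\cH$. The map $\tilde\Theta$ identifies each $\nu\cH_\lambda$ with $\nu\cH$. Therefore $(\cH_\lambda,A)$ is a homotopy of formal analytic foliations.

On $L$, the differential $d\cH_1=(f,s)^*\tilde\Theta$ is close to $A=(f,s)^*\Theta$. On $U\setminus L$, both are equal to $df$. Hence the linear homotopy from $A$ to $d\cH_1$ on $U$ consists of epimorphisms and is supported in $L$. This proves Lemma~\ref{lem-glue}.

\section{Double folds come from flows}

\subsection{Scheme of the proof}
We enclose the two critical points of $h$ in a spherical shell and restrict $h$ to the spheres $\{s=t\}$ of this shell. The critical values of these restrictions trace curves in the plane $J\times\R$. We need a flow transverse to the products of these curves with $\Sigma$, and the regularized differential prescribes the side from which it must cross each curve.

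The prescriptions can conflict only where two curves meet. At such a point the flow may be forced to move backwards in $t$. The next proposition allows it to turn around without acquiring zeros.

\subsection{Reversing a vector field}

\begin{proposition}\label{prop-rev}
Let $q\ge2$ and $N=\Sigma\times[0,1]$. There exist a closed connected hypersurface $\Gamma$ in the interior of $N$, separating $\Sigma\times\{0\}$ from $\Sigma\times\{1\}$, and a homotopy $w_\lambda$ of non-vanishing vector fields on $N$, such that:
\begin{itemize}
\item $w_\lambda=\partial_t$ for $\lambda=0$ and near $\partial N$;
\item $w_1$ is transverse to $\Gamma$ and points to the side containing $\Sigma\times\{0\}$.
\end{itemize}
\end{proposition}

\begin{proof}
Identify $N$ with $\{1\le|u|\le2\}\subset\R^q$, so that $\partial_t=u/|u|$. For even $q$, let $\Omega$ be the ball $\{|u|\le 3/2\}$. For odd $q\ge3$, let $\Omega$ be this ball with two small $1$-handles attached. In both cases $\Gamma=\partial\Omega$ is connected and $\chi(\Omega)=(-1)^q$.

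The map $\partial_t\colon\Gamma\to S^{q-1}$ has degree $1$. The outward normal has degree $\chi(\Omega)$, so the inward normal has degree $(-1)^q\chi(\Omega)=1$. By Hopf's theorem, $\partial_t|_\Gamma$ is homotopic to the inward normal. Extend this homotopy to $N$ using a tubular neighborhood of $\Gamma$.
\end{proof}

\begin{remark}
This is where Part 1 fails for $q=1$: a field on a segment that turns back and then forward again must vanish. For $q=2$ one may take $w_1=\cos\vartheta(t)\,\partial_t+\sin\vartheta(t)\,\partial_y$, where $\vartheta$ goes from $0$ to $\pi$ and back. The attracting and the repelling zero are then replaced by two closed orbits.
\end{remark}

\subsection{Proof of Lemma \ref{lem-fold}}
We start with the pair \eqref{eq-fold}.

\medskip\noindent\textbf{Choose the shell.}
Take $a>1$ such that the segment $[-a,a]\times\{0\}$ lies in $\cO$. Let $\kappa\ge0$ be a smooth convex function on $\R^{p+1}$ of superlinear growth, whose zero set is a compact neighborhood of this segment contained in $\cO$. Put $s=z+R\kappa$. For large $R$ and $a'=a+1$, the set $\{s\le a'\}$ is a compact subset of $\cO$.

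The function $s$ is convex and takes values less than $-a$. So it has no critical points in
$$
W=\{-a\le s\le a\},
$$
and its level sets $S_t=\{s=t\}$, $|t|\le a$, are $p$-spheres. We may assume that $b_0$ is supported in the interior of $W$, in the region where $s=z$. Then
$$
A=(dy,\ dh-b_0\,ds),
$$
and the form $dh-b_0\,ds$ has no zeros in $\cO$.

The last property survives a small compactly supported perturbation of $h$, and such a perturbation is a homotopy of formal analytic foliations. So we may assume that $h|_{S_t}$ is a generic one-parameter family of functions \cite{Ce}. This means that $h|_{S_t}$ is a Morse function with distinct critical values for all but finitely many $t$, and at each exceptional $t$ one of the following occurs:
\begin{itemize}
\item there is one birth--death point, and all critical values are distinct;
\item the function is Morse, exactly two critical values coincide, and their derivatives with respect to $t$ differ.
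\end{itemize}

\medskip\noindent\textbf{Assign signs to the critical points.}
Let $C\subset W$ be the compact set of critical points of all the functions $h|_{S_t}$. On $C$ we have $dh=\mu\,ds$ for a continuous function $\mu$, and $\mu\ne b_0$. Thus $C$ is the disjoint union of the compact sets
$$
C_\pm=\{c\in C\mid \pm(\mu(c)-b_0(c))>0\}.
$$
Along a branch $c(t)$ of Morse critical points, $\mu=\frac d{dt}h(c(t))$.

A \emph{crossing} is a pair $(c_+,c_-)\in C_+\times C_-$ with $s(c_+)=s(c_-)$ and $h(c_+)=h(c_-)$. Call it \emph{good} if $\mu(c_+)>\mu(c_-)$ and \emph{bad} if $\mu(c_+)<\mu(c_-)$. By genericity, there are finitely many crossings, they lie on different spheres, and each is either good or bad. Since $b_0=0$ near $\partial W$, the levels $t_1,\dots,t_r$ of the bad crossings belong to $(-a,a)$.

\medskip\noindent\textbf{Turn the flow around at the bad crossings.}
For small $\delta>0$, the segments $[t_i-\delta,t_i+\delta]\subset(-a,a)$ are disjoint and contain no other exceptional levels. Put $N_i=\Sigma\times[t_i-\delta,t_i+\delta]$. Apply Proposition~\ref{prop-rev} to each $N_i$, and extend the fields by $\partial_t$. We obtain hypersurfaces $\Gamma_i\subset N_i$ and non-vanishing fields $w_\lambda$ on $\Sigma\times\R$.

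Next we move the $i$-th crossing from $\Sigma\times\{t_i\}$ to $\Gamma_i$. Let $c_\pm(t)$ be its two branches, and put
$$
D_i(t)=h(c_+(t))-h(c_-(t)).
$$
As the crossing is bad, $D_i$ is positive for $t<t_i$ and negative for $t>t_i$. Choose a smooth function $\tilde D_i$ on $N_i$ that equals $D_i$ near $\partial N_i$, has $\Gamma_i$ as its regular zero level, and satisfies $|\tilde D_i|\le2\max|D_i|$. It is positive on the lower side of $\Gamma_i$, so
\begin{equation}\label{eq-back}
d\tilde D_i(w_1)>0\quad\text{on }\Gamma_i.
\end{equation}

Let $\beta_i$ be a smooth function on $W$ that equals $1$ near $c_+(t_i)$ and $0$ near all other critical points of $h|_{S_{t_i}}$. We fix it before choosing $\delta$. Put $\pi=(y,s)\colon\Sigma\times\cO\to\Sigma\times\R$ and
$$
k_\lambda=
\begin{cases}
h+\lambda\,\beta_i\cdot\bigl((\tilde D_i-D_i)\circ\pi\bigr)&\text{on }\pi^{-1}(N_i),\\
h&\text{elsewhere.}
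\end{cases}
$$
On each fiber $\{y\}\times S_t$ over $N_i$, the added term is $\beta_i$ times a constant of size $O(\delta)$. It is locally constant near the critical points. Hence, for small $\delta$, the function $k_\lambda$ takes values in $J$ and has the same critical points on each fiber as $h$.

Only the critical value at $c_+(t)$ changes, and it changes by $O(\delta)$. So over $N_i$ the only critical values of $k_1$ that can coincide are those at $c_+$ and $c_-$. Their difference is $\tilde D_i$.

At a point $e\in\Sigma\times C$, the form $dk_\lambda$ vanishes on the fiber of $\pi$. So its value on a lift of $w_\lambda$ does not depend on the lift; denote this value by $\mu_\lambda(e)$. Then $\mu_\lambda(e)$ is continuous in $(\lambda,e)$, and it equals $\mu$ for $\lambda=0$ and outside the sets $\pi^{-1}(N_i)$.

Put $\Phi=(y,k_1,s)\colon\Sigma\times\cO\to V\times\R$. We claim that
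\begin{equation}\label{eq-order}
e_\pm\in\Sigma\times C_\pm,\quad \Phi(e_+)=\Phi(e_-)\quad\Longrightarrow\quad \mu_1(e_+)>\mu_1(e_-).
\end{equation}
If $\pi(e_\pm)$ lies outside all $N_i$, this is the definition of a good crossing. If it lies in $N_i$, then it lies on $\Gamma_i$. In this case $\mu_1(e_+)-\mu_1(e_-)=d\tilde D_i(w_1)$, which is positive by \eqref{eq-back}.

\medskip\noindent\textbf{Construct the flow.}
There is a smooth function $B$ on $V\times\R$, vanishing on a neighborhood of $\{|t|\ge a\}$, such that
\begin{equation}\label{eq-B}
\pm(\mu_1-B\circ\Phi)>0\quad\text{on }\Sigma\times C_\pm .
\end{equation}
Indeed, a point of $V\times\R$ has at most two preimages in $\Sigma\times C$. By \eqref{eq-order}, some constant $B$ satisfies \eqref{eq-B} at these preimages. Since $\Sigma\times C_\pm$ are compact, the same constant works over a neighborhood of the point. For $|t|\ge a$ we may take the constant $0$, because $b_0=0$ and $\mu_1=\mu$ over $t=\pm a$. The conditions \eqref{eq-B} are convex, so a partition of unity gives $B$.

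By the covering homotopy property, there is a family of isomorphisms
$$
(\theta_\lambda,\omega_\lambda)\colon T(\Sigma\times\R)\to T\Sigma\oplus\R,\qquad \theta_\lambda(w_\lambda)=0,\quad\omega_\lambda(w_\lambda)=1,
$$
equal to $(dy,dt)$ for $\lambda=0$ and outside all $N_i$. Let $u$ be the coordinate on $J$. On $V\times\R=\Sigma\times J\times\R$, put
$$
\Theta=(\theta_1,\ du-B\,\omega_1).
$$
This is an epimorphism onto $\pr^*TV$, with kernel spanned by $w_1+B\,\partial_u$. It equals $d\pr$ for $|t|\ge a$.

\medskip\noindent\textbf{Join the double fold to the flow.}
Put $b_1=B\circ\Phi$. Join $b_0$ to $b_1$ by a smooth family of functions $b_\lambda$ on $\Sigma\times\cO$, supported in the interior of $\Sigma\times W$, such that
\begin{equation}\label{eq-b}
\pm(\mu_\lambda-b_\lambda)>0\quad\text{on }\Sigma\times C_\pm .
\end{equation}
This holds for $\lambda=0$ by the definition of $C_\pm$, and for $\lambda=1$ by \eqref{eq-B}. At each point of the source there is at most one inequality to satisfy, and $0$ satisfies it near $\Sigma\times\partial W$. So the family exists, again by a partition of unity. Define
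$$
f_\lambda=(y,k_\lambda),\qquad
A_\lambda=(\pi^*\theta_\lambda,\ dk_\lambda-b_\lambda\,\pi^*\omega_\lambda).
$$

Let us check that $A_\lambda$ is onto. Outside $\Sigma\times W$ it equals $A$. On $\Sigma\times W$ the map $\pi$ is a submersion, so the first component of $A_\lambda$ is onto. The kernel of this component is spanned by the tangent space of the fiber of $\pi$ and a lift of $w_\lambda$. Off $\Sigma\times C$, the second component is non-zero on the tangent space of the fiber. On $\Sigma\times C$, its value on the lift is $\mu_\lambda-b_\lambda$, which is non-zero by \eqref{eq-b}.

Thus $(f_\lambda,A_\lambda)$ is a compactly supported homotopy of formal analytic foliations. It starts at $(f,A)$, and $A_1=(f_1,s)^*\Theta$. This proves Lemma~\ref{lem-fold}.

\section{Foliations with prescribed holonomy}

\subsection{Diophantine quotients on the torus}
Let $R_\alpha$ be the translation of $\T^q$ by $\alpha\in\R^q$. The vector $\alpha$ is \emph{Diophantine} if there are $c,\tau>0$ such that $\operatorname{dist}(\langle k,\alpha\rangle,\mathbb Z)\ge c|k|^{-\tau}$ for all non-zero $k\in\mathbb Z^q$.

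\begin{theorem}[V. Arnold \cite{Ar}; see also \cite{He}]\label{th-Ar}
Let $\alpha$ be Diophantine and $r>0$. Suppose that an analytic diffeomorphism $g$ of $\T^q$ extends holomorphically to $\{|\operatorname{Im}z|<r\}$ and is sufficiently close to the identity there. Then for some $\omega\in\R^q$, the map $g+\omega$ is analytically conjugate to $R_\alpha$.
\end{theorem}

The following consequence is known from \cite{He}.

\begin{proposition}\label{prop-prod}
An analytic diffeomorphism $g$ of $\T^q$ isotopic to the identity is a product of analytic conjugates of translations.
\end{proposition}

\begin{proof}
Approximate an isotopy from $\id$ to $g$ by a piecewise linear path $g^t$ of analytic diffeomorphisms. All $g^t$ and their inverses extend to a common complex neighborhood of $\T^q$ and depend continuously on $t$ there. For a fine partition of $[0,1]$, Theorem~\ref{th-Ar} applies to each factor $g^{t_{j+1}}\circ(g^{t_j})^{-1}$. So each factor has the form $R_{-\omega}\circ\varphi R_\alpha\varphi^{-1}$.
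\end{proof}

\subsection{Proof of Lemma \ref{lem-hol}}
By Proposition~\ref{prop-prod}, the maps $g_i$ belong to a group generated by finitely many maps $\varphi_jR_{2\alpha_j}\varphi_j^{-1}$, with $\varphi_j$ analytic and $\alpha_j\in\R^q\setminus\{0\}$. Let $\Delta$ be a disc with one hole for each generator. Take the foliated $\T^q$-bundle over $\Delta$ that has these generators as holonomy maps around the holes. Extend it as a product along the radii over the unbounded component of $\R^2\setminus\Delta$. It remains to fill the holes.

\medskip\noindent\textbf{Fill a hole with linear models.}
In the chart $\varphi_j$, the holonomy around the $j$-th hole is $R_{2\alpha}$, where $\alpha=\alpha_j$. Insert a pair of pants, foliated in the same way, with holonomy $R_\alpha$ around each of its two inner boundary circles. Choose $\beta\in\R^q$ linearly independent of $\alpha$. On $\mathbb C\times\T^q$, with coordinate $\zeta$ on $\mathbb C$, consider the vector fields
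$$
(2\pi i\zeta,\ \alpha)\qquad\text{and}\qquad(\zeta,\ \pm\beta).
$$
For either sign, they commute and are independent everywhere, so they span an analytic foliation $\cG_\pm$. Over $\zeta\ne0$ it is transverse to the tori, and its holonomy along the unit circle is $R_\alpha$. Fill one inner circle with $\cG_+$ and the other with $\cG_-$.

Doing this for all holes, we get a transversely analytic foliation $\cG$ of a $\T^q$-bundle over $\R^2$. Trivialize this bundle smoothly, keeping the given identification of the fiber over $o$. Then (a) holds.

\medskip\noindent\textbf{Identify the normal bundle.}
Over a filled hole, in the chart $\varphi_j$, the bundle is a principal $\T^q$-bundle and $\cG$ is invariant. So $\nu\cG$ descends to a vector bundle of rank $q$ on the hole. The map $d\cG$, restricted to the translation fields, trivializes it outside the two model discs. The obstruction to extending this trivialization from the boundary of the hole is the sum of two elements of $\pi_1(SO(q))$, one for each disc.

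A linear reflection of $\R^q$ that fixes $\alpha$ and reverses $\beta$ carries the descended bundle of $\cG_+$ to that of $\cG_-$. So the two elements differ by conjugation with a reflection. This conjugation acts on $\pi_1(SO(q))$ as multiplication by $-1$, and the sum vanishes. Hence (b) holds, and Lemma~\ref{lem-hol} is proved.

\appendix
\section{From transversely analytic to analytic foliations}\label{app}

\begin{proof}[Proof of Proposition \ref{prop-model}]
Write the foliation as $\sigma^*\cE$, as in Section~\ref{sec-part1}. Then $\sigma\colon M\to E$ is transverse to $\cE$. By \cite{Gr}, there is an analytic map $\sigma_1$ arbitrarily $C^1$-close to $\sigma$. Join $\sigma$ to $\sigma_1$ by a smooth path $\sigma_\lambda$ of maps transverse to $\cE$.

The pullback of $\cE$ to $M\times[0,1]$ is a transversely analytic foliation transverse to all slices $M\times\{\lambda\}$. So there is a smooth vector field tangent to its leaves that projects to $\partial_\lambda$. Since $M$ is closed, this field integrates to an isotopy. The isotopy moves points along the leaves in $M\times[0,1]$. Therefore it carries $\sigma^*\cE$, with its transverse structure, to the analytic foliation $\sigma_1^*\cE$.
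\end{proof}

\end{document}
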